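\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\dv}{div}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Ancient flows with nonnegative Ricci curvature]{No nonstatic ancient Ricci flow with nonnegative Ricci curvature and Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By locating $\ell$-centers, we study the blow-down of an ancient Ricci flow with nonnegative Ricci curvature. We prove that the flow is Ricci flat if one time slice has Euclidean volume growth. This extends a theorem of Perelman for nonnegative curvature operator. We also confirm a conjecture of Deng--Wang--Zhang: a noncollapsed flow of this kind is Ricci flat if its tangent flow at infinity is. Both results follow from a local estimate for the Ricci curvature, valid in every dimension.
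\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $(M^n,g(t))$, $t\in(-\infty,0]$, be an ancient Ricci flow such that
\begin{equation}\label{ric}
\Ric\ge0\quad\text{on }M\times(-\infty,0].
\end{equation}
Every smooth Ricci flow in this paper is connected and complete, with bounded curvature on compact time intervals. With $\omega_n$ the volume of the Euclidean unit ball, put
\[
\V_t(x,r)=\frac{\Vol_{g(t)}B_t(x,r)}{\omega_nr^n},\qquad \AVR(g(t))=\lim_{r\to\infty}\V_t(x,r).
\]

Perelman \cite[11.4]{P} showed that $\AVR=0$ on every nonflat $\kappa$-solution, and based his compactness theorem on this fact. His assumption $\Rm\ge0$ was later replaced by nonnegative bisectional curvature \cite{Ni}, nonnegative complex sectional curvature \cite{CW} and the weak PIC1 condition \cite{BCW}. For shrinking solitons, (\ref{ric}) suffices \cite{CN}. For general flows satisfying (\ref{ric}) there are static exceptions, such as the Eguchi--Hanson metric. We show that there are no others.

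\begin{theo}\label{main}
Let $(M^n,g(t))$ be an ancient Ricci flow satisfying (\ref{ric}). If $\AVR(g(t_0))>0$ for some $t_0$, then $g(t)$ is a static Ricci flat metric.
\end{theo}

An ancient flow is called \emph{noncollapsed} if its pointed Nash entropy is bounded below. Its blow-down limits, the tangent flows at infinity, are then possibly singular shrinking solitons \cite{B2}. In general they may be Ricci flat cones. The next result excludes this through a curvature estimate near the $\ell$-centers (see Section 1).

\begin{theo}\label{center}
Let $(M^n,g(t))$ be a noncollapsed ancient Ricci flow which satisfies (\ref{ric}) and is not Ricci flat. Fix $o\in M$ and let $(p_\tau,-\tau)$ be $\ell$-centers of $(o,0)$. For every $A>0$ there are $C_1,C_2>0$ such that
\begin{equation}\label{two}
\frac{C_1}{\tau}\le R(\cdot,-\tau)\le\frac{C_2}{\tau}\quad\text{on }B_{-\tau}(p_\tau,A\sqrt\tau),\quad\tau\gg1.
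\end{equation}
In particular, no tangent flow at infinity is Ricci flat.
\end{theo}

\begin{cor}\label{conj}
Let $(M^n,g(t))$ be a noncollapsed ancient Ricci flow.
\begin{enumerate}
\item If (\ref{ric}) holds and one tangent flow at infinity is a Ricci flat cone, then $g(t)$ is a static Ricci flat metric with $\AVR>0$.
\item If $\Ric\ge\varepsilon Rg$ for some $\varepsilon>0$, then $M$ is compact or $g(t)$ is Ricci flat.
\end{enumerate}
\end{cor}

The closest earlier work is that of Deng--Wang--Zhang \cite{DWZ}. For noncollapsed flows satisfying (\ref{ric}), they proved that either $\AVR\equiv0$ or all tangent flows at infinity are Ricci flat cones. They also proved that a noncollapsed Ricci pinched flow is compact unless all its tangent flows at infinity are such cones. Corollary \ref{conj}(1) confirms \cite[Conjecture 1.6]{DWZ}, which concerns the remaining case.

These results follow from a local estimate.

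\begin{theo}\label{local}
For every $n\ge2$ and $v>0$ there is $C=C(n,v)$ with the following property. If a Ricci flow $(M^n,g(t))$, $t\in[-r^2,0]$, satisfies
\[
\Ric\ge-r^{-2}\ \text{ on }B_0(x,r)\times[-r^2,0],\qquad\V_0(x,r)\ge v,
\]
then $|\Ric|(x,0)\le Cr^{-2}$.
\end{theo}

This is the analogue of \cite[11.6]{P} under a lower Ricci bound. In dimension three such estimates are due to Simon--Topping \cite{ST}. The Eguchi--Hanson metric shows that $\Ric$ cannot be replaced by $\Rm$ in the conclusion. Limits of flows with Ricci curvature and volume bounded below were studied earlier by Hallgren \cite{H}.

Theorem \ref{center} is modeled on the work of Zhao--Zhu \cite{ZZ}, which builds on \cite{BCMZ}. On a steady soliton for which the global Harnack inequality is unavailable, they locate the $\ell$-centers, prove a two-sided estimate like (\ref{two}) there, and extract a nonflat soliton from the rescaled flows. Our proof of Theorem \ref{local} rests on two new arguments. First, when the rescaled flows have a static limit, the Bianchi identity and the sign of $\Ric$ prevent the singular set from acting as a source of scalar curvature (Lemma \ref{source}). Second, a limit that leaves a static cone produces an \emph{expanding} soliton, which we exclude by a maximum principle (Lemma \ref{noexp}).

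Section 1 collects the known results that we use. In Section 2 we locate the $\ell$-centers and construct limit flows. Section 3 contains the curvature estimates for static limits. In Section 4 we construct and exclude the expanding soliton. The main theorems are proved in Section 5.

\section{Preliminaries}

We write $\Box=\partial_t-\Delta$. The curvature radius $r_{\Rm}(x,t)$ is the supremum of all $r$ such that $|\Rm|\le r^{-2}$ on $B_t(x,r)\times[t-r^2,t+r^2]$, wherever the flow is defined.

\subsection{Ricci limit spaces}
Let $X$ be a pointed Gromov--Hausdorff limit of complete manifolds $(M_i^n,x_i)$ with $\V(x_i,1)\ge v>0$ and $\Ric\ge-1/L_i$ on $B(x_i,L_i)$, where $L_i\to\infty$. We give $X$ the measure $\mathcal H^n$.

\begin{lem}[\cite{Co,CC1,CC2,St}]\label{cc}
\ \begin{enumerate}
\item Volumes of balls converge, also along convergent sequences of such spaces. The ratio $\V(z,r)$ is nonincreasing in $r$. The density $\theta(z)=\lim_{r\to0}\V(z,r)\le1$ equals $1$ outside a set of dimension at most $n-2$.
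\item If $\V(z,\cdot)$ is constant, then $X$ is a metric cone with vertex $z$. Every line in $X$ splits off. A cone $X$ has the form $\R^k\times Y$, where $Y$ is a cone with a unique vertex.
\item If $\Sigma$ is closed and $\mathcal H^{n-1}(\Sigma)=0$, then each $z\notin\Sigma$ is joined to almost every point by a minimizing geodesic in $X\setminus\Sigma$.
\item Nonnegative local weak solutions of the heat equation on $X$ satisfy the scale invariant parabolic Harnack and mean value inequalities.
\end{enumerate}
\end{lem}

The statements in (1) on volume convergence and density also hold locally under any fixed lower Ricci bound.

\subsection{Local estimates for the Ricci flow}

\begin{lem}\label{std}
There are $\delta_n,C_n>0$ such that the following hold on any Ricci flow.
\begin{enumerate}
\item If $\Ric(\cdot,s)\ge-\delta_nr^{-2}$ on $B_s(z,r)$ and $\V_s(z,r)\ge1-\delta_n$, then $|\Rm|(\cdot,t)\le(t-s)^{-1}$ on $B_t(z,\delta_nr)$ for $0<t-s\le(\delta_nr)^2$.
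\item If $\Ric(\cdot,t)\le r^{-2}$ on $B_t(p,r)$, then $\Box\sqrt{r^2+d_t(p,\cdot)^2}\ge-C_n/r$ in the barrier sense. If the same bound holds on $B_t(p',r)$, then $\frac d{dt}d_t(p,p')\ge-C_n/r$.
\item If $|\Ric|\le\Lambda r^{-2}$ on $B_t(z,r)\times[t-r^2,t]$, then positive functions with $|\Box u|\le\Lambda r^{-2}u$ satisfy interior parabolic Harnack and H\"older estimates there, with constants depending only on $n,\Lambda$.
\end{enumerate}
\end{lem}

Part (1) is pseudolocality \cite[10.1]{P}, \cite{CTY}, combined with \cite{CM}. Part (2) follows from \cite[8.3]{P}. Part (3) follows from the local Li--Yau estimate of \cite{BCP}, by comparing $u$ on each cylinder with the caloric function having the same boundary values.

\subsection{$\mathcal L$-length and the heat kernel}
For $\tau=t-s>0$, the reduced distance is
\[
\ell_{x,t}(z,s)=\frac1{2\sqrt\tau}\inf_\gamma\int_0^\tau\sqrt\sigma\,\big(R+|\dot\gamma|^2\big)_{g(t-\sigma)}\,d\sigma,
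\]
where $\gamma$ runs from $x$ to $z$. We call $(z,s)$ an \emph{$\ell$-center} of $(x,t)$ if $\ell_{x,t}(z,s)\le n/2$. By \cite[7.1, 9.5]{P}, such points exist, and the heat kernel satisfies
\begin{equation}\label{lower}
K(x,t;z,s)\ge(4\pi\tau)^{-n/2}e^{-\ell_{x,t}(z,s)}.
\end{equation}

Put $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$, and let $\mathcal N_{x,t}(\tau)$ be the pointed Nash entropy. The set $P^*(x,t;r)$ consists of all $(x',t')$ such that $|t'-t|\le r^2$ and the $W_1$-distance between $\nu_{x,t;t-r^2}$ and $\nu_{x',t';t-r^2}$ is less than $r$.

\begin{lem}[Bamler]\label{bam}
Let the time interval of the flow contain $[t-2\tau,t]$, and put $s=t-\tau$.
\begin{enumerate}
\item $d_{W_1}(\nu_{x,t;s},\nu_{x',t;s})\le d_t(x,x')$. There is a point $x^*$, called an $H_n$-center, with $\int d_s(x^*,\cdot)^2d\nu_{x,t;s}\le H_n\tau$, where $H_n$ depends only on $n$.
\item If $\V_t(x,\sqrt\tau)\ge v$, then $\mathcal N_{x,t}(\tau)\ge-\Lambda(n,v)$.
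\item If $\mathcal N_{x,t}(\tau)\ge-\Lambda$, then $K(x,t;z,s)\le C(n,\Lambda)\tau^{-n/2}e^{-d_s(x^*,z)^2/9\tau}$.
\item If $\mathcal N_{x,t}(\tau)\ge-\Lambda$ and $0<\sigma<\eta\le\eta_0(n,\Lambda)$, then
$\{r_{\Rm}<\eta\sigma\sqrt\tau\}\cap P^*(x,t;\sqrt\tau)$
is covered by at most $C(n,\Lambda,\eta)\sigma^{2-n-\eta}$ sets $P^*(x_j,t_j;\sigma\sqrt\tau)$.
\end{enumerate}
\end{lem}

See \cite[Lemma 2.7, Proposition 3.12, Theorems 8.1 and 7.2]{B1} for (1)--(3), and \cite[Proposition 11.2, Corollary 17.2]{B2} for (4). The noncompact case is treated in \cite[Appendix A]{B3}; see also \cite[Section 2]{DWZ}.

\section{Location of $\ell$-centers and limit flows}

We begin with a distance estimate. Related estimates appear in \cite{ST,H}.

\begin{lem}\label{dist}
There are $\tau_0,C,v_1>0$, depending only on $n,v$, such that the following hold for $0<t-s\le\tau_0$.
\begin{enumerate}
\item If $\Ric\ge-1$ on $B_s(x,10)\times[s,t]$ and $\V_s(x,1)\ge v$, then $|d_t-d_s|\le C\sqrt{t-s}$ on $B_s(x,2)$, and $B_t(x,\frac12)\subset B_s(x,1)$.
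\item If $\Ric\ge-1$ on $B_t(x,100)\times[s,t]$ and $\V_t(x,\frac12)\ge v$, then $\V_s(x,1)\ge v_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{cc}(1) and Gromov compactness, there is $c(n,v)>0$ such that each ball $B_s(z,r)$, with $z\in B_s(x,2)$ and $r\le1$, contains a point $z'$ with $\V_s(z',cr)\ge1-\delta_n$. Take $r=\sqrt{t-s}/(c\delta_n)$. Pseudolocality gives, for $s<t'\le t$,
\begin{equation}\label{good}
d_s(z,z')\le C\sqrt{t-s},\qquad|\Rm|\le(t'-s)^{-1}\ \text{ on }B_{t'}(z',\sqrt{t-s}).
\end{equation}
Integrating Lemma \ref{std}(2) for two such points, we get $d_t(z_1',z_2')\ge d_s(z_1',z_2')-C\sqrt{t-s}$. Also $d_t\le e^{t-s}d_s$ on $B_s(x,3)$. The triangle inequality gives the distance estimate. The inclusion follows because balls are connected.

(2) Put $v_1=(2e)^{-n}v$. For $s\le s'\le t$ we have $B_{s'}(x,10)\subset B_t(x,100)$, and $dg_{s'}\ge e^{-n}dg_t$ there. If $\V_{s'}(x,1)\ge v_1/2$, then the inclusion in (1) improves this to $\V_{s'}(x,1)\ge v_1$. The claim follows by continuity in $s'$.
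\end{proof}

Let $0<w\le1$ and $0\le b<\infty$. A pointed flow $(M,g(t),x)$, $t\in[-L,b]$, is \emph{$(w,L)$-controlled} if $R\ge-1/L$ everywhere and
\[
\Ric(z,t)\ge-1/L,\quad\V_t(z,r)\ge w-1/L\qquad\text{for all }t,\ z\in B_t(x,L),\ r\le L.
\]
A \emph{$w$-sequence} is a sequence of $(w,L_i)$-controlled flows $(M_i,g_i(t),x_i)$ with a common $b$ and $L_i\to\infty$. A statement holds \emph{on bounded sets} if, for each $D$, it holds on $\{t\ge-D,\ d_t(x_i,\cdot)\le D\}$ for all large $i$. Lemma \ref{dist}, applied at a large scale, gives
\begin{equation}\label{holder}
|d_t-d_s|\le C(n,w)\sqrt{|t-s|}\quad\text{on bounded sets}.
\end{equation}

We note two consequences. By volume convergence, $\V_t(z,r)$ changes arbitrarily little over times that are small compared with $r^2$. Also, if $(z_i,t_i)$ stay in a bounded set and $0<\rho_i\le C$, then the flows $\rho_i^{-2}g_i(t_i+\rho_i^2t)$, based at $z_i$ and restricted to suitable time intervals, again form a $w$-sequence.

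\begin{prop}\label{loc}
There is $C=C(n,w)$ such that, along any $w$-sequence, for $(z,t)$ and $s<t$ in bounded sets,
\begin{equation}\label{gauss}
K(z,t;\cdot,s)\le\frac C{(t-s)^{n/2}}\exp\Big(-\frac{d_s(z,\cdot)^2}{10(t-s)}\Big)\quad\text{on }M_i.
\end{equation}
Every $\ell$-center of $(z,t)$ at time $s$ lies in $B_s(z,C\sqrt{t-s})$.
\end{prop}

\begin{proof}
Let $\tau=t-s$ and apply (\ref{good}) starting at time $s-n^2\tau$. We obtain a point $z'$ which stays within $C\sqrt\tau$ of $z$ and has $|R|(z',\cdot)\le1/\tau$ on $[s,t]$. The constant path shows that $(z',s)$ is an $\ell$-center of $(z',t)$. By (\ref{lower}) and Lemma \ref{bam}(2),(3), an $H_n$-center of $(z',t)$ lies within $C\sqrt\tau$ of $z'$. By Lemma \ref{bam}(1), an $H_n$-center of $(z,t)$ then lies within $C\sqrt\tau$ of $z$. Now Lemma \ref{bam}(3) gives (\ref{gauss}), and (\ref{lower}) gives the last assertion.
\end{proof}

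By (\ref{holder}), after passing to a subsequence, the time slices of a $w$-sequence converge to spaces $X_t$, $t\le b$, whose volume ratios are all at least $w$. The identity maps converge to proper $1$-Lipschitz surjections $\pi_{s,t}:X_s\to X_t$. We call this the \emph{limit flow} and denote its base point by $x$. We write $(z_i,t_i)\to(z,t)$ if $t_i\to t$ and $z_i\to z$ in the convergence of the time-$t$ slices.

A point $z\in X_t$ is \emph{regular} if $\theta(z)=1$. Pseudolocality, applied from a slightly earlier time, shows that $r_{\Rm}$ is bounded below near such a point. Conversely, $r_{\Rm}\to0$ along every sequence converging to a singular point. So the regular set is open, the convergence is smooth there, and the limit solves the Ricci flow equation with $\Ric\ge0$. Each slice has connected regular part by Lemma \ref{cc}(3).

We call the limit \emph{static up to $T$} if $\Ric=0$ at all regular points with $t\le T$, and $\pi_{s,t}$ is an isometry for $s\le t\le T$. We then write $X$ for these slices and $\mathcal R$ for their regular part.

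\begin{lem}\label{static}
The limit flow is static up to $T$ if $R=0$ at one regular point of $X_T$, or if $X_T$ is a metric cone. The singular set of $X$ then has local Minkowski dimension at most $n-4$.
\end{lem}

\begin{proof}
Suppose that $R=0$ at a regular point of $X_T$. The strong maximum principle gives $R=0$ on the regular part of $X_T$. By (\ref{good}), some world line is regular throughout $[T-1,T]$, so $R=0$ along it. Repeating the argument, we get $\Ric=0$ at all regular points with $t\le T$.

By (\ref{holder}) and (\ref{gauss}), $P^*$-neighborhoods are comparable to ordinary parabolic neighborhoods on bounded sets. By Lemma \ref{bam}(4), the singular points in a bounded set are therefore covered by $C_\eta\sigma^{2-n-\eta}$ parabolic balls of radius $\sigma$.

Fix $s<t\le T$. Let $\Sigma\subset X_t$ be the image of all singular points with times in $[s,t]$. It is closed and has dimension at most $n-2$. Over $X_t\setminus\Sigma$ the map $\pi_{s,t}$ is a Riemannian isometry. By Lemma \ref{cc}(3) its inverse is $1$-Lipschitz, and so extends to an isometric embedding $\iota:X_t\to X_s$. The set $\iota(X_t\setminus\Sigma)$ is open and closed in $X_s\setminus\iota(\Sigma)$, which is connected. Hence $\iota$ is onto, and $\pi_{s,t}$ is an isometry.

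Some time slice in $[T-1,T]$ meets at most $C_\eta\sigma^{4-n-\eta}$ of the covering balls. This gives the dimension bound.

Finally, let $X_T$ be a cone. We argue as in \cite[11.4]{P}. On the regular part the dilation field $Z$ satisfies $\nabla Z=\mathrm{id}$, so $\Rm(Z,\cdot)=0$. Differentiating $\Ric(Z,\cdot)=0$ twice gives $(\Delta\Ric)(Z,Z)=2R$. Since $\Ric\ge0$ at earlier times, $0\ge\partial_t\Ric(Z,Z)=2R$ at time $T$. So the first case applies.
\end{proof}

\section{Curvature estimates for static limits}

For a $w$-sequence, choose positive $\epsilon_i\to0$ such that $R_i\ge-\epsilon_i$ everywhere and $\Ric_i\ge-\epsilon_i$ on bounded sets. Put $u_i=R_i+2n\epsilon_i>0$. Then $\Box u_i\ge0$ everywhere, and
\begin{equation}\label{ui}
|\Ric_i|\le u_i,\qquad\Box u_i\le2u_i^2\quad\text{on bounded sets}.
\end{equation}
On the limit flow define
\[
\bar R(z,t)=\sup\{\limsup R_i(z_i,t_i):(z_i,t_i)\to(z,t)\}\in[0,\infty].
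\]
This function is upper semicontinuous and equals $R$ at regular points.

Let $\mathcal P(w)$ be the statement that $R_i(x_i,0)$ is bounded along every $w$-sequence. Equivalently, there is $L$ such that $R(x,0)\le L$ on every $(w,L)$-controlled flow. Pseudolocality gives $\mathcal P(1)$, and $\mathcal P(w)$ implies $\mathcal P(w')$ for $w'\ge w-1/(2L)$. We shall prove $\mathcal P(w)$ for all $w>0$ by contradiction. Thus, until the end of Subsection 5.1, we assume that
\begin{equation}\label{crit}
w\in(0,1)\text{ is the largest number for which }\mathcal P(w)\text{ fails}.
\end{equation}

\begin{lem}\label{barR}
The limit of any $w$-sequence has the following properties.
\begin{enumerate}
\item If $\V_t(z,r)\ge w'>w$, then $\bar R(z,t)\le C(w')r^{-2}$. In particular, if $\bar R(z,t)=\infty$, then $\theta(z)=w$, $X_t$ is a cone with vertex $z$, and the limit is static up to $t$.
\item $\bar R$ is continuous on $\{\bar R<\infty\}$.
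\item Suppose that $\bar R$ is bounded for times in $[s,t]$, that $\bar R\le a$ on $X_s$, and that $2a(t-s)<1$. Then $\bar R\le a/(1-2a(t-s))$ on $X_t$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $w''\in(w,w')$ and let $(z_i,t_i)\to(z,t)$. There is $c>0$, depending only on $n,w,w',w''$, such that $\V_{t'}(z',r')\ge w''$ for large $i$ whenever $|t'-t_i|\le cr^2$, $d_{t'}(z_i,z')\le cr$ and $r'\le r$. After rescaling, $\mathcal P(w'')$ gives the bound. If $\theta(z)=w$, then $\V_t(z,\cdot)\equiv w$, and Lemmas \ref{cc}(2) and \ref{static} apply.

(2) By (\ref{ui}) and Lemma \ref{std}(3), the $u_i$ are locally equicontinuous there. They converge on the dense regular set.

(3) By Lemma \ref{std}(2), $\xi=\sqrt{1+d_t(x_i,\cdot)^2}$ satisfies $\Box\xi\ge-C$. Let $\varphi'=2\varphi^2$ with $\varphi(s)=a$. Choose $N$ large in terms of the bound for $\bar R$. For each $\sigma>0$, the maximum principle on a large ball gives $u_i\le\varphi+\sigma e^{Nt}\xi$ for large $i$. Let $i\to\infty$ and $\sigma\to0$.
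\end{proof}

On a static limit, Lemma \ref{static} provides cutoff functions $\eta_j$ which vanish near the singular set, tend to $1$ on $\mathcal R$, and satisfy $\int|\nabla\eta_j|^2\to0$ locally. Consequently an equation
\begin{equation}\label{remove}
\Box F=\dv V+G,
\end{equation}
valid on the regular part of an open set, holds weakly on the whole set if $F,V,G$ are locally bounded in that set. Indeed, testing with $F\eta_j^2$ times a fixed squared cutoff gives $\nabla F\in L^2_{\rm loc}$, and one can then let $j\to\infty$ in the weak formulation.

Suppose that a static limit has a point of density $w$. Then $X=\R^k\times Y$, where $Y$ is a cone with a unique vertex. Let $y$ be the coordinate on $\R^k$, let $r$ be the radial function on $Y$, and put $m=n-k$. The points of density $w$ form the set $\{r=0\}$. They are singular, so $m\ge4$.

\begin{lem}\label{source}
In this situation, let $h\ge0$ be a smooth symmetric $2$-tensor on $\mathcal R\times(-\infty,T)$, with trace $H$, such that
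\begin{equation}\label{lin}
\partial_th_{ij}=\Delta h_{ij}+2R_{ikjl}h_{kl},\qquad\dv h=\tfrac12dH.
\end{equation}
If $H$ is locally bounded in $\{r>0\}\times(-\infty,T)$, then it is locally bounded in $X\times(-\infty,T)$.
\end{lem}

\begin{proof}
Put $a=h(\partial_r,\partial_r)$ and $c_j=h(\partial_r,\partial_{y_j})$, and let $J$ be the trace of $h$ over $TY$. Then $0\le a\le J\le H$ and $|c_j|\le H$. Let $Z=r\partial_r$, so that $\nabla Z$ is the projection onto $TY$. Let $V$ be the $TY$-component of $h(Z)$. The metric is Ricci flat, and its curvature annihilates $Z$ and $\partial_{y_j}$. So (\ref{lin}) gives
\begin{gather*}
\Box H=\Box J=0,\qquad\Box(r^2a)=-4\dv V+2J,\\
\dv\big(h(Z)-\tfrac12HZ\big)=J-\tfrac m2H.
\end{gather*}
These equations have the form (\ref{remove}), so they hold weakly on $\{r>0\}$.

Denote averages over the link of $Y$ by a tilde. Regard them as functions on $\R^k\times(\R^m\setminus0)$, radial in the second factor, and let $\Box_0$ be the Euclidean heat operator. Testing with functions of $(y,r,t)$, we obtain
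\begin{gather}
\Box_0\tilde H=\Box_0\tilde J=0,\qquad\Box_0\tilde a=2r^{-2}(\tilde J-m\tilde a),\label{av1}\\
r\partial_r\tilde a+m\tilde a+r\sum_j\partial_{y_j}\tilde c_j=\tfrac r2\partial_r\tilde H+\tilde J.\label{av2}
\end{gather}
The set $\{r=0\}$ is polar. Hence the nonnegative caloric functions $\tilde H,\tilde J$ extend across it as locally integrable supercaloric functions \cite[Chapter 7]{W}. We claim that the measure $\Box_0\tilde H$ vanishes.

Fix a test function $\zeta(y,t)\ge0$. Write $H_\zeta(r)=\int\tilde H\zeta\,dy\,dt$, and similarly for the other functions. By (\ref{av1}), $(r^{m-1}H_\zeta')'$ and $(r^{m-1}J_\zeta')'$ are integrable near $0$. So there are $0\le\beta\le\alpha$ such that, as $r\to0$,
\[
r^{m-1}H_\zeta'\to-(m-2)\alpha,\qquad r^{m-2}H_\zeta\to\alpha,\qquad r^{m-2}J_\zeta\to\beta.
\]
Here $\alpha$ is a positive dimensional multiple of the integral of $\zeta$ against $\Box_0\tilde H$. Since $\zeta\ge0$ is arbitrary, the pairing of $\tilde a$ or $\tilde c_j$ with any test function is $O(r^{2-m})$.

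Equation (\ref{av2}) now gives $(r^ma_\zeta)'=\big(\beta-\frac{m-2}2\alpha+o(1)\big)r$. Therefore
\[
r^{m-2}a_\zeta\to\gamma,\qquad2\gamma=\beta-\tfrac{m-2}2\alpha.
\]
The last equation in (\ref{av1}) gives
\[
(r^{m-1}a_\zeta')'=\frac{-2(\beta-m\gamma)+o(1)}r.
\]
This is compatible with $a_\zeta=O(r^{2-m})$ only if $\beta=m\gamma$. It follows that $\gamma=\alpha/2$ and $\beta=m\alpha/2$. As $\beta\le\alpha$ and $m>2$, we get $\alpha=0$, which proves the claim.

Thus $\tilde H$ is smooth across $\{r=0\}$. The mean value inequality on $B(z,r(z)/2)\times[t-r(z)^2/4,t]$ bounds $H(z,t)$ by a fixed multiple of a local supremum of $\tilde H$.
\end{proof}

For points $(z_i,t_i)$ in a $w$-sequence, put
\[
I_i(\rho)=\inf\{u_i(z,t_i+\rho^2):z\in B_{t_i+\rho^2}(z_i,\rho)\}.
\]

\begin{lem}\label{step}
There is $C_*=C_*(n,w)\ge1$ with the following property. Consider a $w$-sequence with $b=1$, and take $(z_i,t_i)=(x_i,0)$. If $I_i(1)\le\mu_i\to0$ and $\epsilon_i/\mu_i\to0$, then
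\[
\limsup_{i\to\infty}I_i(\lambda)/\mu_i\le C_*\quad\text{for every }\lambda\in(0,\tfrac12].
\]
\end{lem}

\begin{proof}
Pass to a subsequence realizing the upper limit. Choose $p_i\in B_1(x_i,1)$ with $u_i(p_i,1)\le2\mu_i$. Since $\Box u_i\ge0$, the set $\{u_i(\cdot,\frac12)\le4\mu_i\}$ has $\nu_{p_i,1;1/2}$-measure at least $\frac12$. By (\ref{gauss}), it meets a ball $B_{1/2}(x_i,D)$ in volume at least $c$, where $D,c>0$ depend only on $n,w$. Hence, along a subsequence, it contains points converging to a regular point $p\in\bar B(x,D)$. So $R(p,\frac12)=0$, and the limit is static up to $\frac12$.

By the Harnack inequality, $u_i/\mu_i$ is locally bounded on $\mathcal R\times(-\infty,\frac12)$. Thus $\Ric_i/\mu_i$ subconverges smoothly there to a solution $h\ge0$ of (\ref{lin}), with $H=\lim u_i/\mu_i$. The Harnack inequality near $p$ also gives $H(p,\frac12-\sigma)\le C_n$ for all small $\sigma>0$.

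Near a point of density greater than $w$, the $u_i$ are bounded by Lemma \ref{barR}(1). Lemma \ref{std}(3) then bounds $H$ near that point in terms of its value at a later regular point. Lemma \ref{source} treats the points of density $w$, if there are any. So $H$ is locally bounded, and it is a weak solution of the heat equation on all of $X\times(-\infty,\frac12)$. Lemma \ref{cc}(4) gives $H\le C_*$ on $B(x,1)\times[0,\frac14]$. Evaluate at a regular point of $B(x,\lambda)$ at time $\lambda^2$.
\end{proof}

\begin{prop}\label{interior}
If the limit of a $w$-sequence is static up to $T$, then $\bar R=0$ for $t<T$.
\end{prop}

\begin{proof}
By Lemma \ref{barR}(2) it suffices to prove finiteness. Suppose that $\bar R(z,t)=\infty$ with $t<T$. The usual point picking, together with (\ref{holder}), gives $(z_i,t_i)\to(z,t)$ along a subsequence such that $Q_i=u_i(z_i,t_i)\to\infty$ and
\[
u_i(z',t')\le4Q_i\quad\text{if }d_{t_i}(z_i,z')+|t'-t_i|^{1/2}\le A_iQ_i^{-1/2},
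\]
where $A_i\to\infty$.

Fix $0<\rho_0<\sqrt{T-t}$. Put $\lambda=1/(2C_*)$ and $\delta_i=\rho_0I_i(\rho_0)+\sqrt{\epsilon_i}$. The limit is static, so $\delta_i\to0$. We claim that for large $i$,
\begin{equation}\label{iter}
I_i(\rho)\le\delta_i/\rho\quad\text{for all }\rho=\lambda^j\rho_0,\ j\ge0.
\end{equation}
Otherwise, along a subsequence, this holds at some $\rho_i$ and fails at $\lambda\rho_i$. Rescale by $\rho_i^{-2}$, which replaces $\epsilon_i$ by $\epsilon_i\rho_i^2$. Lemma \ref{step} with $\mu_i=\delta_i\rho_i$ gives $1/\lambda\le C_*$, which is false.

Take $\rho$ in (\ref{iter}) comparable to $Q_i^{-1/2}$. Lemma \ref{std}(3) gives $I_i(\rho)\ge cQ_i$. Hence $Q_i^{1/2}\le C\delta_i$, a contradiction.
\end{proof}

\section{Construction of expanding Ricci solitons}

Proposition \ref{interior} gives no information at the last static time. In this section we show that a static cone of density $w$ remains static. Suppose otherwise. After a translation and a rescaling, we have a $w$-sequence with $b=1$ such that
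\begin{equation}\label{leave}
\begin{gathered}
X_0=X=\R^k\times Y,\qquad\theta(x)=w,\\
\text{the limit is static up to $0$, but not up to any $T>0$.}
\end{gathered}
\end{equation}
We take $y(x)=0$. By Lemmas \ref{static} and \ref{barR}, for $t>0$ the function $\bar R$ is finite and continuous, and $R>0$ at regular points.

We obtain a soliton potential from the heat flow of the squared radial function. Such potentials were used under stronger curvature assumptions in \cite{DSS}. A dot denotes $\partial_t$.

\begin{lem}\label{psi}
For $0\le t\le1$ we have $X_t=\R^k\times Y_t$ and $\pi_{0,t}=\mathrm{id}\times\pi_t$. There is a continuous function $\psi\ge0$ on the flow $Y_t$ which satisfies, on the regular part,
\begin{equation}\label{hj}
\Box\psi=-\tfrac m2,\qquad W:=\psi-|\nabla\psi|^2\ge0,\qquad\dot\psi^2\le RW.
\end{equation}
For every $z\in Y$, the function $\varrho=2\sqrt\psi$ satisfies
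\begin{equation}\label{rho}
|\varrho(\pi_tz,t)-r(z)|\le C\sqrt t,\qquad\big|\tfrac d{dt}\varrho(\pi_tz,t)\big|\le\bar R^{1/2}\quad\text{for a.e. }t.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: caloric functions.} On $B_{-1}(x_i,4D)$, approximate $d(x,\cdot)^2/4$ and $y$ uniformly by solutions of $\Delta\Psi_i=n/2$ and $\Delta y_i=0$, as in \cite{CC1}. Multiply them by a Cheeger--Colding cutoff $\eta$, equal to $1$ on the $D$-ball and supported in the $2D$-ball, with $D|\nabla\eta|+D^2|\Delta\eta|\le C$. Let $D=D_i\to\infty$ slowly. The resulting compactly supported functions converge smoothly on $\mathcal R$. By the Cheng--Yau estimate, with $d=d_{-1}(x_i,\cdot)$,
\[
|\Psi_i|+|\nabla\Psi_i|^2+|y_i|^2\le C(1+d^2),\qquad|\Delta\Psi_i|+|\nabla y_i|+|\Delta y_i|\le C.
\]

Extend them to $[-1,1]$ as bounded solutions of $\Box\Psi_i=-n/2$ and $\Box y_i=0$. The norms of their gradients are subsolutions. By Lemma \ref{bam}(1) and (\ref{gauss}), the gradient bounds persist and the functions are locally equicontinuous. They subconverge to functions $\Psi,y$, smoothly on the regular part for $t>-1$.

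For $a\in\R^k$ put $\Psi_{i,a}=\Psi_i-\frac12a\cdot y_i+\frac14|a|^2$. For a constant $c$ and $s=t+c$, put
\[
Q=|\nabla\Psi_{i,a}|^2-\Psi_{i,a}+2s\dot\Psi_{i,a}-s^2R_i.
\]
If $\Box F$ is constant, then $\Box|\nabla F|^2=-2|\nabla^2F|^2$ and $\Box\Delta F=2\langle\Ric,\nabla^2F\rangle$. Together with $\Box R=2|\Ric|^2$, this gives
\begin{equation}\label{boch}
\Box Q=-2\big|\nabla^2\Psi_{i,a}-s\Ric_i-\tfrac12g_i\big|^2.
\end{equation}
At time $-1$ we have $Q\le C(1+d^2)$, and $Q\to0$ on $\mathcal R$. Integrate against the heat kernel and use (\ref{gauss}). Treat $|\nabla(\mathbf e\cdot y_i)|$ in the same way, for unit vectors $\mathbf e\in\R^k$. We obtain
\begin{equation}\label{Q}
Q\le o(1),\qquad|\nabla(\mathbf e\cdot y_i)|\le1+o(1),
\end{equation}
locally uniformly on $\{t>-1\}$ and in $(a,c)$.

Put $\psi_i=\Psi_i-|y_i|^2/4$. At each point choose $a$ equal to the value of $y_i$ there. Then, for every real $s$,
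\begin{equation}\label{psii}
\Box\psi_i\le-\tfrac m2+o(1),\qquad|\nabla\psi_i|^2-\psi_i+2s\dot\psi_i-s^2R_i\le o(1).
\end{equation}
For $t\le0$ the limit has $R=0$. Since $a,c$ in (\ref{Q}) are arbitrary, $\Psi$ and $y$ are independent of $t\in[-1,0]$.

\emph{Step 2: the splitting persists.} Fix a regular point $\omega\in Y$ with $r(\omega)=1$, and let $p_i\to(N^3\mathbf e,N\omega)\in X$. For large $N$, pseudolocality gives $r_{\Rm}(p_i,t)\ge cN$ on $[0,1]$. So $\xi_i=\sqrt{N^2+d_t(p_i,\cdot)^2}-N^3$ satisfies $\Box\xi_i\ge-C/N$. If $z_i\to z\in X$, then
\[
\xi_i(z_i,0)+o(1)\ge\xi_i(z_i,t)\ge\int\xi_i(\cdot,0)\,d\nu_{z_i,t;0}-C/N.
\]
As $i\to\infty$ and then $N\to\infty$, the $1$-Lipschitz functions $\xi_i(\cdot,0)$ tend to $-\mathbf e\cdot y$. By (\ref{gauss}) and $\Box y_i=0$, we get $\mathbf e\cdot y(z,0)\le\mathbf e\cdot y(\pi_{0,t}z,t)$. As $\mathbf e$ is arbitrary, $\pi_{0,t}$ preserves $y$.

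Both $\pi_{0,t}$ and $y:X_t\to\R^k$ are $1$-Lipschitz. Hence $\pi_{0,t}$ embeds each copy of $\R^k$ isometrically. The splitting theorem gives $X_t=\R^k\times Y_t$, with projection $y$.

\emph{Step 3.} Taking $s=0$ in (\ref{Q}), we find in the limit
\[
\Psi-|\nabla\Psi|^2+a\cdot(\nabla_y\Psi-\tfrac12y)\ge0\quad\text{for all }a.
\]
Thus $\psi=\Psi-|y|^2/4$ is independent of $y$, and $\Box\psi=-m/2$. The inequalities in (\ref{hj}) and the second bound in (\ref{rho}) follow from (\ref{psii}). Finally, the representation formula from time $0$ and (\ref{gauss}) give $|\psi(\pi_tz,t)-r^2/4|\le C\sqrt t(r+\sqrt t)$. This is the first bound in (\ref{rho}).
\end{proof}

Put $f=\psi/t$ and $q=(m-3)/2>0$. By (\ref{rho}), $f$ is proper on $Y_t$ and
\begin{equation}\label{vol}
\Vol(Y_t\cap\{f\le s\})\le Ct^{m/2}(1+s)^{m/2}.
\end{equation}
A \emph{blow-up} will mean a limit of the parabolic rescalings of the limit flow about $(x,0)$ by $t_j^{-1}$, where $t_j\to0$, restricted to $t\le3$. By a diagonal argument it is again the limit of a $w$-sequence. By pseudolocality the rescalings converge smoothly at its regular points.

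\begin{lem}\label{decay}
Every blow-up has $R>0$ at its regular points with $t>0$. Moreover,
\begin{equation}\label{Rdecay}
t\bar R\le C(1+f)^{-q}e^{-f},\qquad0<t\le\tfrac12.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: large $f$.} The link of $Y$ is compact, and its points have density greater than $w$. So there are $c>0$ and $w'>w$ with $\V_0(z,cr(z))\ge w'$ whenever $r(z)>0$. A slightly weaker bound persists for $t\ll r(z)^2$. By Lemma \ref{barR}(1) and (\ref{rho}), there is $A$ such that $\bar R\le A/\psi$ wherever $\psi>\max(At,0)$.

Fix a small $\delta>0$. For $t\in[-\delta,1]$ put
\[
\tau=t+2\delta,\qquad F=\psi_i/\tau,\qquad\phi(s)=s^{-q}e^{-s},\qquad B=\phi(F)/\tau.
\]
A direct computation gives
\[
-\phi-(\tfrac m2+s)\phi'-s\phi''=\tfrac12(1+q/s)\phi.
\]
Since $\phi'<0<\phi''$, it follows from (\ref{psii}) that $\Box B\ge B/(2\tau)-o(1)$ on bounded subsets of $\{F\ge8A\}$. On these sets $u_i\le1/(4\tau)$, so $\Box u_i\le u_i/(2\tau)$.

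For $\sigma>0$, compare $u_i$ on $\{F\ge8A\}\cap(B_0(x_i,D)\times[-\delta,1])$ with
\[
B/\phi(8A)+\sigma e^{(n+1/\delta)t}(1+\Psi_i).
\]
For large $i$ this is a supersolution of $\Box-1/(2\tau)$, because the second term absorbs the error $o(1)$. It dominates $u_i$ where $F=8A$. It also does so on the outer boundary if $D$ is large, and at $t=-\delta$ by Proposition \ref{interior}. Apply the maximum principle and let $i\to\infty$, $D\to\infty$, $\sigma\to0$ and $\delta\to0$, in this order. We obtain (\ref{Rdecay}) on $\{f\ge8A\}$.

\emph{Step 2: $\bar R(x,0)=\infty$.} Otherwise $\bar R$ is continuous at $(x,0)$, with value $0$. For $t>0$ it is continuous and independent of $y$. Together with Step 1, this shows that $\sup_{X_t}\bar R$ is bounded on $(0,\frac12]$ and tends to $0$ as $t\to0$. Lemma \ref{barR}(3) then gives $\bar R=0$ on $X_{1/2}$, contrary to (\ref{leave}).

\emph{Step 3.} By Step 2, the diagonal sequence representing a blow-up can be chosen so that again $\bar R(x,0)=\infty$. By Proposition \ref{interior}, the blow-up is not static up to any positive time. So for $t>0$ it has $\bar R<\infty$, and $R>0$ at regular points.

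If $tR$ were unbounded along regular points $(z_j,t_j)$ with $y=0$ and $f\le8A$, then $t_j\to0$. The corresponding blow-up would have $\bar R=\infty$ at a point with $t=1$, which is impossible. This proves (\ref{Rdecay}).
\end{proof}

To obtain self-similarity we use a truncated version of the expander entropy of \cite{FIN}, measured relative to the cone in the spirit of \cite{DS}.

\begin{prop}\label{exp}
Some blow-up has a time-$1$ slice $\R^k\times Y'$ with a proper continuous function $f\ge0$ on $Y'$ such that, on the regular part,
\begin{equation}\label{sol}
\begin{gathered}
\nabla^2f=\Ric+\tfrac12g,\qquad R+|\nabla f|^2=f,\\
\Ric\ge0,\qquad0<R\le C(1+f)^{-q}e^{-f}.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Put $P=W-2t\dot\psi+t^2R$ and $E=\dot\psi-tR$. By (\ref{hj}) and (\ref{boch}),
\begin{equation}\label{P}
\begin{gathered}
0\le P\le2W+2t^2R,\qquad E^2\le RP,\\
\Box P=2|\nabla^2\psi-t\Ric-\tfrac12g|^2.
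\end{gathered}
\end{equation}
By (\ref{Rdecay}) we also have $|\dot\psi|+tR\le C(1+f)^{1/2}e^{-f/2}$. Throughout, $0<t\le\frac12$.

\emph{Step 1.} We first prove
\begin{equation}\label{Wint}
\int_{Y_t}e^{f/4}W\le Ct^{1+m/2}.
\end{equation}
Rescale so that $t=1$. Along a world line, (\ref{rho}) and (\ref{Rdecay}) give $\bar R^{1/2}\le Cs^{-1/2}e^{-r^2/10s}$ at time $s$. Hence $|\varrho\circ\pi_1-r|\le Ce^{-r^2/10}$.

Let $G=1-|\nabla\varrho|$ at regular points with $\psi>0$, and $G=0$ elsewhere. Both $\varrho$ and $\pi_1$ are $1$-Lipschitz. So along each ray of $Y$ we have $G\circ\pi_1\le1-\partial_r(\varrho\circ\pi_1)$ almost everywhere, and therefore
\[
\int_{r_0}^\infty G\circ\pi_1\,dr\le Ce^{-r_0^2/10}.
\]
Now $W\le2\psi G$ and $(\psi e^{f/4})\circ\pi_1\le Ce^{r^2/15}$. Since $\pi_1$ is onto and does not increase volume, (\ref{Wint}) follows.

\emph{Step 2.} Let $F$ be a smooth function on $\R$ which vanishes for large arguments. For fixed $t$,
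\begin{equation}\label{I1}
\frac d{ds}\int_{Y_s}F(\psi/t)=\int_{Y_s}\big(F'(\psi/t)\dot\psi/t-RF(\psi/t)\big).
\end{equation}
To see this, differentiate $\int F(\psi_i/t)\chi(y_i)\,dg_i(s)$ over a large ball in $M_i$, where $\chi$ is a bump function on $\R^k$, and pass to the limit. This is justified because $R_i$ is locally bounded for $s>0$, and hence so are $\dot\psi_i$ and $\dot y_i$ by (\ref{Q}).

The singular set of $Y_t$ has dimension at most $m-2$. So the divergence theorem holds for compactly supported bounded vector fields with bounded divergence. Applied to $F(f)\nabla\psi$, it gives
\begin{equation}\label{I2}
\int_{Y_t}\big(F(f)(\dot\psi+\tfrac m2)+F'(f)|\nabla\psi|^2/t\big)=0.
\end{equation}
Define $\mathcal E_F(t)=t^{-m/2}\int_{Y_t}F(f)-\int_YF(r^2/4)$. From (\ref{I1}) and (\ref{I2}),
\begin{equation}\label{mono}
t\mathcal E_F'(t)=t^{-m/2}\int_{Y_t}\big((F-F')E-F'P/t\big).
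\end{equation}

Suppose that $|F(\sigma)|+|F'(\sigma)|\le\Lambda e^{\sigma/4}$ for $\sigma\ge0$. For $s\le t$, the right side of (\ref{I1}) is then at most $C\Lambda s^{m/2-1}$ in absolute value. Integrate over $s\in(0,t)$, using volume convergence at $s=0$. This gives $|\mathcal E_F(t)|\le C\Lambda$.

\emph{Step 3.} Fix $\lambda\in(\frac12,1)$ and $S>1$. Let $\Phi=e^\varphi$, where $\varphi$ is smooth and
\[
\varphi(0)=0,\quad\tfrac14\le\varphi'\le\lambda,\quad\varphi'=\lambda\text{ on }[0,S],\quad\varphi'=\tfrac14\text{ on }[S+1,\infty).
\]
Apply (\ref{mono}) to cutoffs of $\Phi$ and integrate in time. By (\ref{Wint}) and dominated convergence we may remove the cutoff. Thus
\[
\int_\delta^{1/2}t^{-m/2}\int_{Y_t}\big(\Phi'P/t-(\Phi-\Phi')E\big)\frac{dt}t\le C(\Phi),
\]
uniformly in $\delta$. By (\ref{P}),
\[
|(\Phi-\Phi')E|\le\frac{\Phi'P}{2t}+\frac{(\Phi-\Phi')^2}{2\Phi'}\,tR.
\]
We have $\Phi'\ge\frac14$ and $(\Phi-\Phi')^2/\Phi'\le4e^{\lambda f}\big((1-\lambda)^2+1_{\{f\ge S\}}\big)$. Since $\frac m2-q=\frac32$, (\ref{vol}) and (\ref{Rdecay}) give
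\[
t^{-m/2}\int_{Y_t}e^{\lambda f}\,tR\le C(1-\lambda)^{-3/2}.
\]
The part of this integral over $\{f\ge S\}$ tends to $0$ as $S\to\infty$, uniformly in $t$. Divide by $|\log\delta|$, and let $\delta\to0$ and then $S\to\infty$. We obtain
\[
\limsup_{\delta\to0}\frac1{|\log\delta|}\int_\delta^{1/2}t^{-1-m/2}\int_{Y_t}P\,\frac{dt}t\le C(1-\lambda)^{1/2}.
\]
Letting $\lambda\to1$ shows that the left side is zero.

Hence there are $t_j\to0$ for which the same integral over $[t_j/2,2t_j]$ tends to $0$. Take the corresponding blow-up. By (\ref{hj}), (\ref{rho}) and (\ref{Rdecay}), the functions $\psi/t_j$ subconverge, smoothly on the regular part. The limit has $P=0$ for $\frac12<t<2$. So (\ref{P}) gives $\nabla^2\psi=t\Ric+\frac12g$ and $E=0$, and therefore $W=t^2R$. At $t=1$ these identities and Lemma \ref{decay} give (\ref{sol}).
\end{proof}

The function $Re^f$ is familiar from lower bounds for the scalar curvature of expanders, as in \cite{De}. We show that under $\Ric\ge0$ it cannot attain its maximum.

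\begin{lem}\label{noexp}
The space $Y'$ in Proposition \ref{exp} does not exist.
\end{lem}

\begin{proof}
Let $o$ be a minimum point of $f$. Put $f_0=f(o)$ and $\sigma=f-f_0$. By Lemma \ref{cc}(3), a regular point $z$ can be joined to points arbitrarily near $o$ by minimizing geodesics in the regular set. Along them $f''\ge\frac12$. Evaluate $f$ at their midpoints and endpoints. With $d=d(o,z)$, we obtain
\begin{equation}\label{convex}
d^2/8\le\sigma(z)\le|\nabla f|(z)\,d-d^2/4\le|\nabla f|^2(z).
\end{equation}
In particular, $0<R=f-|\nabla f|^2\le f_0$.

Put $U=Re^f$ and $T=Rg-2\Ric$. Since $\nabla R=-2\Ric(\nabla f)$ and $\dv T=0$,
\begin{equation}\label{U}
e^{-f}\nabla U=T(\nabla f),\qquad\dv(e^{-f}\nabla U)=\tfrac{m-2}2R+R^2-2|\Ric|^2.
\end{equation}
Thus $|\nabla\log U|\le|\nabla f|$, so $U$ extends continuously to $Y'$. It tends to $0$ at infinity, because $q>0$.

We claim that
\begin{equation}\label{alg}
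(2|\Ric|^2-R^2)|\nabla f|^2\le|T(\nabla f)|^2=R^2|\nabla\log U|^2.
\end{equation}
Let $\mu$ be the largest eigenvalue of $\Ric$. If $\mu\le R/2$, then $2|\Ric|^2\le2\mu R\le R^2$. If $\mu>R/2$, then $|\Ric|^2\le\mu^2+(R-\mu)^2$, so $2|\Ric|^2-R^2\le(2\mu-R)^2$. In this case every eigenvalue of $T$ has absolute value at least $2\mu-R$. This proves (\ref{alg}).

Suppose that $U(o)<c<\max U$. The set $\{U>c\}$ has compact closure, which does not contain $o$. By (\ref{convex}) there is $p\ge1$ such that $R\le p|\nabla f|^2$ on this set. By (\ref{U}) and (\ref{alg}),
\[
\dv(e^{-f}U^p\nabla U)\ge\tfrac{m-2}2RU^p>0
\]
there. Integrating against $(U-c)_+$ gives a contradiction. As in (\ref{I2}), the singular set contributes no boundary term.

Therefore $U\le U(o)\le f_0e^{f_0}$, which means that
\[
|\nabla f|^2\ge\sigma+f_0(1-e^{-\sigma}).
\]
Since $m>2$ and $f_0>0$, we can choose $0<\gamma<1+f_0$ such that $\beta=(\frac m2+f_0)/\gamma<\frac m2$. For small $s$ we have $|\nabla f|^2\ge\gamma\sigma$ on $\{\sigma<s\}$. Also $\Delta f=\frac m2+R\le\beta\gamma$. The function $G(s)=\int(s-\sigma)_+>0$ therefore satisfies
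\[
\beta\gamma G\ge\int(s-\sigma)_+\Delta f=\int_{\{\sigma<s\}}|\nabla f|^2\ge\gamma(sG'-G).
\]
So $s^{-1-\beta}G$ is nonincreasing near $0$, and $G(s)\ge cs^{1+\beta}$ for small $s$. But (\ref{convex}) gives $G(s)\le Cs^{1+m/2}$. This contradicts $\beta<m/2$.
\end{proof}

Thus (\ref{leave}) is impossible. Combining this with Section 3, we obtain the following.

\begin{theo}\label{finite}
Under (\ref{crit}), on the limit of any $w$-sequence, $\bar R$ is bounded on $\{t\le b-\delta\}$ for each $\delta>0$.
\end{theo}

\begin{proof}
Otherwise, moving the base points and taking a diagonal sequence, we find a $w$-sequence with $b>0$ and $\bar R(x,0)=\infty$. By Lemma \ref{barR}(1), $X_0$ is a cone with $\theta(x)=w$, and the limit is static up to $0$. By Lemma \ref{static} there is a last time $T\le b$ up to which it is static. Since (\ref{leave}) is impossible, $T=b$. Proposition \ref{interior} now gives $\bar R(x,0)=0$, a contradiction.
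\end{proof}

\section{Proofs of main theorems}

\subsection{Proof of Theorem \ref{local}}

We first show that (\ref{crit}) is impossible. Take a $w$-sequence with $b=0$ and $Q_i=R_i(x_i,0)\to\infty$. By point picking, after shifting time and discarding later times, we may assume that the flows rescaled by $Q_i$ have a limit with $\bar R\le4$.

Call $(z,t)\in M_i\times[-1,0)$ \emph{bad} if $|t|R_i(z,t)>\frac14$. In the rescaled limit, $\bar R>\frac14$ somewhere at time $-1$. Otherwise Lemma \ref{barR}(3) would give $\bar R(x,0)\le\frac12$. So, along a subsequence, the original flows have bad points $(z_i,t_i)\to(x,0)$.

The limit of the original flows is static up to $0$ by Lemma \ref{barR}(1). By Proposition \ref{interior}, there are $\tau_i\to0$ such that all bad points in $B_0(x_i,1)\times[-1,0)$ have $|t|\le\tau_i$.

Replace $(z_i,t_i)$ by a bad point $(z,t)$ satisfying
\[
t\le4t_i,\qquad d_0(z_i,z)\le\tau_i^{-1/4}|t_i|^{1/2},
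\]
as long as there is one. The total displacement is at most $2\tau_i^{1/4}$, so the process stays in $B_0(x_i,1)$ and terminates. Now rescale by $|t_i|^{-1}$ about $(z_i,0)$. The new limit satisfies
\[
\bar R(x,-1)\ge\tfrac14,\qquad\bar R\le\frac1{4|t|}\quad\text{for }t<-4.
\]
By Theorem \ref{finite}, $\bar R$ is bounded on $\{t\le-1\}$. Lemma \ref{barR}(3), applied from time $-N$, gives $\bar R(x,-1)\le1/(2N)$ for all $N>4$. This is a contradiction. Hence $\mathcal P(w)$ holds for all $w\in(0,1]$.

Suppose now that Theorem \ref{local} fails. Normalize $r=100$ and take counterexamples with $|\Ric_i|(x_i,0)\to\infty$. The lower Ricci bound gives $Q_i=R_i(x_i,0)\to\infty$. By Lemma \ref{dist}(2) and Bishop--Gromov comparison, there are $w,\tau_0>0$ such that
\[
\V_t(z,\rho)\ge w\quad\text{for }t\in[-\tau_0,0],\ z\in B_t(x_i,1),\ \rho\le1.
\]
Also $R_i\ge-n$ on $M_i\times[-1,0]$ by the maximum principle. The flows $Q_i^{1/2}g_i(Q_i^{-1/2}t)$ therefore form a $w$-sequence which violates $\mathcal P(w)$. \qed

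\subsection{Proofs of Theorems \ref{main}, \ref{center} and Corollary \ref{conj}}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{local} at $(x,t_0)$ with $v=\AVR(g(t_0))$, and let $r\to\infty$. This gives $\Ric(\cdot,t_0)=0$. Since $0\le\Box R\le2R^2$, the strong maximum principle gives $R=0$ before $t_0$, and the weak maximum principle gives $R=0$ after $t_0$. By (\ref{ric}), $\Ric\equiv0$.
\end{proof}

On a noncollapsed ancient flow, Perelman's $\nu$-functional is uniformly bounded below \cite{CMZ}. By \cite[Section 13]{KL}, there is thus $\kappa\in(0,1]$ such that
\begin{equation}\label{kappa}
R(\cdot,t)\le r^{-2}\text{ on }B_t(z,r)\quad\Longrightarrow\quad\V_t(z,r)\ge\kappa.
\end{equation}

\begin{proof}[Proof of Theorem \ref{center}]
Let $o_\tau^*$ be an $H_n$-center of $(o,0)$ at time $-\tau$. By (\ref{lower}) and Lemma \ref{bam}(3), $d_{-\tau}(p_\tau,o_\tau^*)\le C\sqrt\tau$. The ball $B_{-\tau}(o_\tau^*,2\sqrt{H_n\tau})$ has $\nu_{o,0;-\tau}$-measure at least $\frac12$, and hence volume at least $c\tau^{n/2}$. Bishop--Gromov comparison and Theorem \ref{local} give the upper bound in (\ref{two}).

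By Theorem \ref{main}, $\AVR\equiv0$. So for each $(z,t)$ there is a largest radius $\rho(z,t)$ with $\V_t(z,\rho)=\kappa/2$. We claim that
\begin{equation}\label{scale}
R(z,t)\ge c(n,\kappa)\rho(z,t)^{-2}.
\end{equation}
Normalize $\rho(z,t)=1$. By (\ref{kappa}), $R(z',t)>1$ for some $z'\in B_t(z,1)$. Lemma \ref{dist}(2) and Theorem \ref{local} give $R\le C$ on $B_t(z,5)\times[t-c,t]$. The H\"older estimate in Lemma \ref{std}(3) then gives $R(z',t-c')\ge\frac12$, and the Harnack inequality gives (\ref{scale}).

Suppose that the lower bound in (\ref{two}) fails. Then there are $\tau_j\to\infty$ and $z_j\in B_{-\tau_j}(p_{\tau_j},A\sqrt{\tau_j})$ with $\tau_jR(z_j,-\tau_j)\to0$. By (\ref{scale}), $\rho_j=\rho(z_j,-\tau_j)$ satisfies $\tau_j/\rho_j^2\to0$. Lemma \ref{dist}(1) at scale $\rho_j$ and volume convergence give $\V_0(z_j,\rho_j/4)\ge\kappa/4$ for large $j$.

On the other hand, (\ref{ric}) implies $\ell_{o,0}(p,-\tau)\ge d_0(o,p)^2/(4\tau)$. Hence
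\[
d_0(o,z_j)\le(A+\sqrt{2n})\sqrt{\tau_j}=o(\rho_j).
\]
It follows that $\AVR(g(0))>0$, a contradiction. This proves (\ref{two}).

Finally, consider a tangent flow at infinity along scales $\tau_j$. On its regular part the metrics and the conjugate heat kernels converge smoothly, and the limit kernel is positive \cite{B2}; see also \cite[Section 2]{DWZ}. A regular point at time $-1$ is thus a limit of points $z_j$ with $K(o,0;z_j,-\tau_j)\ge c\tau_j^{-n/2}$. By Lemma \ref{bam}(3), these lie within $A\sqrt{\tau_j}$ of $p_{\tau_j}$ for some $A$. By (\ref{two}), the limit has positive scalar curvature at that point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
In (1), the flow is Ricci flat by Theorem \ref{center}, and (\ref{kappa}) gives $\AVR\ge\kappa$. In (2), condition (\ref{ric}) holds because $R\ge0$ on ancient flows. If $M$ is noncompact, then every tangent flow at infinity is a Ricci flat cone by \cite[Theorem 1.5]{DWZ}. So (1) applies.
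\end{proof}

\end{document}
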